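\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\UU}{\mathbb U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lloc}{L^2_{\rm loc}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The derivative NLS in $L^2$]{Soliton resolution and stability for the
derivative nonlinear Schr\"odinger equation in $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper concerns the behavior for large times of solutions to
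\[ iq_t+q_{xx}+i(|q|^2q)_x=0,\qquad x\in\R, \]
with arbitrary data in the scaling-critical space $L^2(\R)$. First, we prove
soliton resolution. Every solution splits into solitons and bound states of
solitons, prescribed by the spectrum of its initial datum, and a remainder that
tends to zero in $L^2$ on unit intervals, uniformly in their position. Spectral
singularities, multiple or infinitely many eigenvalues, and algebraic solitons
are all allowed. Second, we show that the algebraic solitons are orbitally
stable in $L^2$ and in $H^1$ without modulation of the scale, and that nearby
solutions converge locally to a soliton.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General introduction}
Our subject is the derivative nonlinear Schr\"odinger equation (DNLS)
\begin{equation}\label{dnls}
iq_t+q_{xx}+i(|q|^2q)_x=0,\qquad q(0)=q_0\in L^2(\R),
\end{equation}
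a model for Alfv\'en waves in a magnetized plasma \cite{Mj}. It conserves the
mass and, for $H^1$ data \cite{HO}, the energy:
\[
M(q)=\int|q|^2,\qquad
E(q)=\int|q_x|^2-\tfrac32\Im(|q|^2q\bar q_x)+\tfrac12|q|^6 .
\]
Its symmetries include translations, phase rotations, and the scaling
$q\mapsto\rho^{1/2}q(\rho^2t,\rho x)$, which leaves the mass unchanged.

Kaup and Newell \cite{KN} found a Lax pair for \eqref{dnls}, as well as its
solitons. These are indexed by the points $\zeta=\rho e^{i\alpha}$ of
\[ \UU=\{\zeta\ne0:\ 0<\arg\zeta\le\pi\}, \]
and have the form $e^{4i\rho^2t}Q_\zeta(x+4t\Re\zeta)$, where
\begin{equation}\label{sol}
\begin{gathered}
Q_\zeta(x)=R_\zeta(x)\exp\Big(-2ix\Re\zeta-\frac{3i}4\int_0^xR_\zeta^2\Big),\\
R_\zeta^2=\frac{8\rho\sin^2\alpha}{\cosh(4\rho x\sin\alpha)+\cos\alpha}
\quad(\alpha<\pi),\qquad
R_{-\rho}^2=\frac{16\rho}{1+16\rho^2x^2}.
\end{gathered}
\end{equation}
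Thus $Q_\zeta$ has mass $4\arg\zeta$ and velocity $-4\Re\zeta$. The solitons
with $\zeta<0$ decay like $1/|x|$ and are called \emph{algebraic}.

We shall use the following results on the Cauchy problem.

\begin{theorem}[\cite{BP,HKNV,HKV}]\label{thm:gwp}
Schwartz data give global Schwartz solutions of \eqref{dnls}, and the solution
map extends to a continuous map $\R\times L^2\to L^2$. If a set of Schwartz
data is bounded and equicontinuous in $L^2$, so is the union of its orbits.
\end{theorem}

By density, the orbits that start from a convergent sequence in $L^2$ also form
an equicontinuous set. Hence their translates are precompact in $\Lloc$.

\subsection{Main results and related literature}
Remainders will be measured in the norm
\[ \|w\|_*=\sup_{y\in\R}\|w\|_{L^2(y,y+1)} . \]
In Section \ref{sec:map} we attach to each $q\in L^2$ an at most countable
multiset $Z_q\subset\UU$ and a finite positive measure $\mu_q$ on $\R$. Both
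are conserved, and
\begin{equation}\label{trace}
M(q)=4\sum_{\zeta\in Z_q}\arg\zeta+\mu_q(\R).
\end{equation}
The nonreal points of $Z_q$ are the zeros of the inverse transmission
coefficient $a(z)$. Its real points are the embedded eigenvalues that arise as
limits of such zeros when $q$ is approximated by Schwartz functions. The
measure $-\frac\pi2\xi\,d\mu_q(\xi)$ is the boundary value of $\log|a|$.

We call $\phi\in L^2$ \emph{reflectionless} if $\mu_\phi=0$. Proposition
\ref{prop:refl} shows that such a $\phi$ is an $N$-soliton when $Z_\phi$ has
$N$ points, and is $Q_\zeta$ up to phase and translation when
$Z_\phi=\{\zeta\}$. A \emph{bound state of velocity $c$} is a reflectionless
$\phi\ne0$ such that $-4\Re\zeta=c$ for all $\zeta\in Z_\phi$.

\subsubsection{\bf Long-time asymptotics}
Modified scattering for small localized solutions of \eqref{dnls} is proved in
\cite{HN}. Solutions without solitons were analyzed by nonlinear steepest
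descent in \cite{KV,LPS}. The closest earlier result is due to Jenkins, Liu,
Perry and Sulem \cite{JLPS1}. They proved soliton resolution, with an explicit
dispersive term, for an open dense subset of the weighted space $H^{2,2}$. On
that set $a$ has finitely many zeros, all simple, and none on the real axis. In
\cite{JLPS2} the same authors constructed global solutions with arbitrary
spectral singularities, and left their long-time behavior open. Algebraic
solitons do not occur for any datum in $H^{2,2}$.

For related results on other integrable equations, see \cite{BJM} for the
focusing cubic NLS, \cite{GGM} for the Benjamin--Ono equation, and \cite{XC}
for the defocusing cubic NLS in $L^2$. Our first theorem removes all
assumptions on the datum.

\begin{theorem}[Soliton resolution]\label{thm:main}
Let $q_0\in L^2(\R)$, let $q$ solve \eqref{dnls}, and put $Z=Z_{q_0}$,
$\mu=\mu_{q_0}$.

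\emph{(i)} Every sequence $t_n\to\infty$ has a subsequence with the following
property. There are at most countably many bound states $\phi_k$, of velocities
$c_k$, and points $x_{k,n}$ such that
\[
Z=\bigsqcup_kZ_{\phi_k},\qquad \frac{x_{k,n}}{t_n}\to c_k,\qquad
|x_{k,n}-x_{l,n}|\to\infty\quad(k\ne l),
\]
\[
\lim_{J\to\infty}\limsup_{n\to\infty}
\Big\|q(t_n)-\sum_{k\le J}\phi_k(\cdot-x_{k,n})\Big\|_*=0 .
\]
The nonreal points of each $Z_{\phi_k}$ are simple.

\emph{(ii)} Suppose that distinct points of $Z=\{\zeta_j\}$ have distinct real
parts and that its real points are simple. Then there are functions
$x_j(t),\gamma_j(t)$ such that $x_j(t)/t\to-4\Re\zeta_j$,
$|x_j(t)-x_l(t)|\to\infty$ for $j\neq l$, and, for every $J$,
\[
\limsup_{t\to\infty}\Big\|q(t)-\sum_{j\le J}
e^{i\gamma_j(t)}Q_{\zeta_j}(\cdot-x_j(t))\Big\|_*^2\le4\sum_{j>J}\arg\zeta_j .
\]

\emph{(iii)} If $\xi_0\in\R$ is neither an atom of $\mu$ nor the real part of a
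point of $Z$, then
\[
\lim_{t\to\infty}\int_{-\infty}^{-4\xi_0t}|q(t,x)|^2dx
=\mu\big((\xi_0,\infty)\big)+4\sum_{\zeta\in Z,\ \Re\zeta>\xi_0}\arg\zeta .
\]
\end{theorem}

\begin{remark}
In particular, $\|q(t)\|_*\to0$ if and only if $Z$ is empty. Bound states cannot
be dropped from (i), since solitons of equal velocity form breathers. How the
eigenvalues on one vertical line are grouped may depend on the subsequence.
Part (iii) says that the radiation spreads ballistically, with its mass
distributed according to $\mu$. We do not claim a rate of decay or a formula
for its phase.
\end{remark}

\begin{remark}
If $q_0\in H^1$, then $q(t)$ is bounded in $H^1$ \cite{BP,BLP}. Since
$\|w\|_\infty^2\lesssim\|w\|_*\|w\|_{H^1}$, the remainders then tend to zero in
$L^\infty$ in the double limit. If $q_0\in L^1\cap L^2$, then $Z$ has no real
points, because $a$ is continuous in $(z,q)\in\overline{\C_+}\times L^1$ and
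$|a|\ge1$ on $\R_-$.
\end{remark}

\subsubsection{\bf Stability of solitons}
For $\zeta\in\C_+$, orbital stability of $Q_\zeta$ in $H^1$ is due to Guo and
Wu \cite{GW} and to Colin and Ohta \cite{CO}; see \cite{YFL} for $L^2$. The
algebraic solitons are degenerate. They all have mass $4\pi$, zero energy and
$a\equiv1$, so none of these conserved quantities detects their scale. Kwon and
Wu \cite{KW} proved that they are stable up to a time-dependent rescaling. We
show that no rescaling is needed.

\begin{theorem}[Stability]\label{thm:stab}
Let $\zeta\in\UU$ and let $X$ be $L^2$ or $H^1$. For every $\eps>0$ there is
$\delta>0$ such that $\|q_0-Q_\zeta\|_X<\delta$ implies
\[ \sup_{t\in\R}\ \inf_{y,\gamma\in\R}\|q(t)-e^{i\gamma}Q_\zeta(\cdot-y)\|_X<\eps . \]
If $\Re\zeta<0$, and in particular if $Q_\zeta$ is algebraic, there are moreover
$\zeta'\in\UU$ with $|\zeta'-\zeta|<\eps$ and functions $x(t),\gamma(t)$ such
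that, as $t\to\infty$,
\[
x(t)/t\to-4\Re\zeta',\qquad
e^{-i\gamma(t)}q(t,\cdot+x(t))\to Q_{\zeta'}\ \text{ in }\Lloc .
\]
\end{theorem}

\subsection{Some discussions}
\begin{itemize}
\item[1.] Our starting point is an idea of Chen, Liu and Lu \cite{CLL} for the
sine-Gordon equation. Space and time enter the scattering relations only through
a factor that is unimodular on the real axis. Estimates can therefore be made
uniform in $(x,t)$, and rough scattering data can be approximated by smooth ones
to obtain local decay. In \cite{CLL} the uniform estimate is a resolvent bound,
which needs a bounded reflection coefficient and finitely many eigenvalues.
Neither is available here. We replace it by Lemma \ref{lem:pos} on the positive
axis and by Lemma \ref{lem:hardy} on the negative axis.

\item[2.] Algebraic solitons are invisible in $a$. To keep track of them we
represent an eigenvalue $\zeta$ by the circular arc from $\bar\zeta$ to $\zeta$,
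which becomes a full circle when $\zeta<0$. The circles can be read off from a
continuous branch of $\arg a$ on $\R_-$, and this branch is additive up to an
error of $\pi/2$ when the potential is cut in two. This yields a conserved
measure that is continuous on $L^2$ and remembers the scale of each algebraic
soliton.

\item[3.] Several tools come from earlier work. Trace formulas for regular
potentials appear in \cite{JLPS1,BP,HKV}. Bahouri and Perelman \cite{BP}
combined profile decompositions, the factorization of $a$ and Darboux
transformations. The truncation argument in Lemma \ref{lem:approx} follows
\cite{TT}, and the $\bar\partial$ estimate in Proposition \ref{prop:ray} follows
\cite{DM}. The factor $h_n$ in Lemma \ref{lem:hardy} acts as a definitizing
polynomial \cite{La}. That limit profiles are reflectionless is a dynamical
analogue of Remling's theorem \cite{Re}.
\end{itemize}

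\subsection{Notations}
We write $\R_\pm$ for the open half-lines, $\C_+$ for the open upper half-plane,
$\sigma_3=\operatorname{diag}(1,-1)$, $F^*(z)=\overline{F(\bar z)}$,
$\partial=\partial_z$, and
\[ \theta(z;x,t)=zx+2z^2t,\qquad\text{so that}\quad \Im\theta=(x+4t\Re z)\Im z . \]
The indicator functions of $(-\infty,x)$ and $(x,\infty)$ are $\one_{<x}$ and
$\one_{>x}$. Inclusions and unions of multisets count multiplicity. The total
mass of a positive measure $\nu$ is $|\nu|$. Measures on the Riemann sphere
converge in the weak sense. We fix a metric $d$ for $\Lloc$.

\subsection{Organization of the paper}
Section \ref{sec:direct} sets up the scattering theory for regular potentials,
and Section \ref{sec:map} extends the spectral data to $L^2$. Section
\ref{sec:unif} contains the estimates that are uniform in $(x,t)$. In Section
\ref{sec:rays} we show that every limit profile is reflectionless, and in Section
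\ref{sec:alg} we find the velocities of the algebraic solitons. The main theorems
are deduced in Section \ref{sec:final}.

\section{Direct Scattering}\label{sec:direct}

\subsection{The Lax pair}
Equation \eqref{dnls} is the compatibility condition of $\psi_x=U\psi$ and
$\psi_t=V\psi$, where
$\mathbf q=\left(\begin{smallmatrix}0&q\\-\bar q&0\end{smallmatrix}\right)$ and
\[
U=-i\lambda^2\sigma_3+\lambda\mathbf q,\qquad
V=-2i\lambda^4\sigma_3+2\lambda^3\mathbf q+i\lambda^2|q|^2\sigma_3
+\lambda(i\sigma_3\mathbf q_x-|q|^2\mathbf q).
\]
Put $z=\lambda^2$ and $\psi=(f,\lambda g)$. Both equations become polynomial in
$z$, and the first reads
\begin{equation}\label{KN}
f_x=-izf+zqg,\qquad g_x=izg-\bar qf .
\end{equation}
For real $z$ both preserve $|f|^2+z|g|^2$. If $(f,g)$ is a solution at $\bar z$,
then $(-z\bar g,\bar f)$ is a solution at $z$.

For $q\in L^1$ and $\Im z\ge0$, the Jost functions $(u_\pm,v_\pm)(x,z;q)$ solve
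\begin{equation}\label{jost}
\begin{aligned}
\partial_xu_-&=zqv_-,&\partial_xv_-&=2izv_--\bar qu_-,\\
\partial_xu_+&=-z\bar qv_+,&\partial_xv_+&=-2izv_++qu_+,
\end{aligned}
\end{equation}
and tend to $(1,0)$ as $x\to\pm\infty$. They are continuous in $(z,q)$ and
holomorphic in $\C_+$. With
$\Psi=\left(\begin{smallmatrix}u_-&zv_+\\v_-&u_+\end{smallmatrix}\right)$, the
columns of $\Psi e^{-izx\sigma_3}$ solve \eqref{KN}. So $a=\det\Psi$ is
independent of $x$, and
\begin{equation}\label{wron}
a=u_-u_+-zv_-v_+,\qquad u_-(x,z)=a(z;q\one_{<x}),\qquad u_+(x,z)=a(z;q\one_{>x}).
\end{equation}
For real $z$ there is a coefficient $b(z)$ such that, with $\theta=zx$,
\begin{gather}
|u_\pm|^2+z|v_\pm|^2=1,\qquad|a|^2+z|b|^2=1,\label{unit}\\
\begin{gathered}
u_-=a\bar u_++zbe^{2i\theta}v_+,\qquad v_-=-a\bar v_++be^{2i\theta}u_+,\\
u_+=a\bar u_-+z\bar be^{-2i\theta}v_- .
\end{gathered}\label{scat}
\end{gather}

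For a Schwartz solution of \eqref{dnls}, $\Psi e^{-i\theta(z;x,t)\sigma_3}$
solves both Lax equations \cite{KN}. Hence $a$ is conserved, and \eqref{scat}
holds at time $t$ with $\theta=\theta(z;x,t)$ and $b=b(\cdot\,;q(0))$. Moreover
\begin{equation}\label{T}
T=\Psi(x,z;q(t))\,e^{-i\theta(z;x-y,t-s)\sigma_3}\,\Psi(y,z;q(s))^{-1}
\end{equation}
is the transfer matrix of the Lax pair from $(y,s)$ to $(x,t)$. It is entire in
$z$ with determinant one. It satisfies $|T_{11}|,|T_{22}|\le1$ on $\R_+$, and
$\|T(\bar z)\|\simeq\|T(z)\|$ on compact subsets of $\C\setminus\{0\}$.

\subsection{Bounds on the Jost functions}
Let $\cD=L^1\cap BV$. This class is dense in $L^2$ and stable under sharp
cutoffs.

\begin{lemma}\label{lem:int}
For $M(q)\le M$ and $\delta\le\arg z\le\pi-\delta$, the functions $u_\pm$ and
$|z|^{1/2}v_\pm$ are bounded, and Lipschitz in $q\in L^2$, with constants
depending only on $M$ and $\delta$. So $\Psi$, $a$ and \eqref{wron} extend to
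$q\in L^2$ and $z\in\C_+$. If $q_n$ is bounded in $L^2$ and
$q_n(\cdot+x_n)\to0$ in $\Lloc$, then $v_\pm(x_n,z;q_n)\to0$.
\end{lemma}

\begin{proof}
By scaling let $|z|=1$. A solution of the first line of \eqref{jost} with data
$(u_0,v_0)$ at $x_0\geq-\infty$ (where $v_0=0$ if $x_0=-\infty$) satisfies
\begin{equation}\label{duh}
v(x)=e^{2iz(x-x_0)}v_0-\int_{x_0}^xe^{2iz(x-y)}\bar q(y)u(y)\,dy .
\end{equation}
Insert this in $u_x=zqv$ and put $k(x)=e^{-2|x|\Im z}$. Fubini's theorem gives
\[ |u(x)|\le C(|u_0|+|v_0|)+\int_{x_0}^x|q|\,(k*|q|)\,|u| . \]
Since $\||q|(k*|q|)\|_1\le M/\Im z$, Gronwall's inequality yields
\begin{equation}\label{gron}
|u(x)|+|v(x)|\lesssim|u_0|+|v_0|,\qquad x\ge x_0 .
\end{equation}
The same argument bounds differences. The last claim follows from \eqref{duh}.
The functions $u_+,v_+$ are treated symmetrically.
\end{proof}

\begin{lemma}\label{lem:bdry}
For $q\in\cD$ and $\Im z\ge0$ we have $|u_\pm|+(1+|z|)|v_\pm|\le C$ and
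\[ |a(z)-1|\le C|z|,\qquad |a(z)-e^{-iM(q)/2}|\le C/|z|, \]
where $C$ depends only on the norm of $q$ in $\cD$. For $q\in L^2$,
\begin{equation}\label{quad}
|u_\pm|^2+|z||v_\pm|^2\le C(M(q)),\qquad0<\arg z\le\pi/2,
\end{equation}
and $a(i\rho)$ tends to $1$ as $\rho\to0$ and to $e^{-iM(q)/2}$ as
$\rho\to\infty$.
\end{lemma}

\begin{proof}
By mollification we may take $q$ smooth. For $(u,v)=(u_-,v_-)$ and $w=v_x$,
\[ u_x=\tfrac1{2i}(|q|^2u+qw),\qquad w_x=2izw-\bar q_xu-\bar qu_x . \]
Gronwall's inequality bounds $u$ and $w$. The bound on $v$ follows from
\eqref{duh} and $2izv=w+\bar qu$, and then $a=1+z\int qv=1+O(|z|)$. With
$m(x)=\int_{-\infty}^x|q|^2$ we have $(e^{im/2}u)_x=\frac1{2i}e^{im/2}qv_x$. One
integration by parts gives the estimate at infinity.

For $q\in\cD$ the left side of \eqref{quad} is bounded and subharmonic in the
first quadrant. It equals $1$ on $\R_+$, and Lemma \ref{lem:int} controls it on
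$i\R_+$. The maximum principle gives \eqref{quad}. The statements for $L^2$
follow by density and Lemma \ref{lem:int}.
\end{proof}

\subsection{The trace formula}
For $\zeta=\rho e^{i\alpha}\in\UU$ let $\sigma_\zeta$ be the measure
$2\,d\varphi$ on the arc $\{\rho e^{i\varphi}:|\varphi|\le\alpha\}$. Its mass is
$4\alpha$. Let $\cN$ be the set of finite measures on the Riemann sphere of the
form
\[ \nu=\mu+\sum_{\zeta\in Z}\sigma_\zeta, \]
where $Z\subset\UU$ is a multiset and $\mu\ge0$ is carried by
$\R\cup\{\infty\}$. The measure $\nu$ determines $Z$ and $\mu$. When $\nu$
carries an index, its parts $Z$ and $\mu$ carry the same index.

For $z\in\C_+$ off the arcs put $L_\nu(z)=-\frac i2\int\frac z{z-w}\,d\nu(w)$
and $a_\nu=e^{L_\nu}$. Integration along each arc gives
\begin{equation}\label{anu}
a_\nu(z)=\prod_{\zeta\in Z}\frac{1-z/\zeta}{1-z/\bar\zeta}\cdot
\exp\Big(-\frac i2\int_\R\frac{z\,d\mu(\xi)}{z-\xi}\Big),
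\end{equation}
so $a_\nu$ is holomorphic in $\C_+$. The first factor is a Blaschke product, to
which the real points of $Z$ do not contribute. The logarithm of the modulus of
the second is the Poisson integral of $-\frac\pi2\xi\,d\mu$. By classical
function theory \cite{RR}, as $\eps\downarrow0$,
\begin{gather}
\log|a_\nu(\xi+i\eps)|\,d\xi\to-\tfrac\pi2\xi\,d\mu\ \text{ vaguely},\qquad
\log|a_\nu(\xi+i\eps)|\to-\tfrac\pi2\xi\tfrac{d\mu}{d\xi}\ \text{ a.e.},\label{bv}\\
\limsup\ \eps\log|a_\nu(\xi+i\eps)|=-\tfrac12\xi\,\mu\{\xi\}
\quad\text{for every }\xi\in\R.\label{atom}
\end{gather}
For real $\chi\in C_c^\infty(\R_-)$ set
\[ K_\chi(w)=-\frac12\Re\int\frac{\xi\chi(\xi)}{\xi-w}\,d\xi . \]
This function is continuous on the sphere, since the jump of the integral across
$\R$ is imaginary. We have $K_\chi(0)=-\frac12\int\chi$, $K_\chi(\infty)=0$ and
$\int K_\chi\,d\sigma_{-\rho}=-2\pi\int_{|\xi|>\rho}\chi$.

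\begin{lemma}\label{lem:N}
\emph{(a)} If $\nu_n\in\cN$ and $\nu_n\to\nu$, then $\nu\in\cN$. Moreover
$Z_n\to Z$ locally in $\UU$, $\mu_n\to\mu$ vaguely on $\R_-$, and
$a_{\nu_n}\to a_\nu$ locally uniformly in $\C_+$.

\emph{(b)} Let $\nu,\nu'\in\cN$ satisfy $|\nu|=|\nu'|$, $a_\nu=a_{\nu'}$, and
$|\int K_\chi\,d(\nu-\nu')|\le\frac\pi2\|\chi\|_1$ for all $\chi$. Then
$\nu=\nu'$.
\end{lemma}

\begin{proof}
(a) List $Z_n$ by decreasing argument, so that $\arg\zeta_{j,n}\le C/j$. Along a
subsequence all the arguments converge, and all the moduli converge in
$[0,\infty]$. Let $Z$ consist of the limits that lie in $\UU$. The arcs with
$j>J$ lie in $\{|\arg w|\le C/J\}$. Hence $\nu-\sum_Z\sigma_\zeta$ is a positive
measure on $\R\cup\{\infty\}$, equal on $\R_-$ to the limit of $\mu_n$.

If $z\in\C_+$ lies on none of the limiting circles, the supports of the $\nu_n$
eventually avoid a neighborhood of $z$. So $L_{\nu_n}(z)\to L_\nu(z)$. The
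$a_{\nu_n}$ are locally bounded by \eqref{anu}, and Vitali's theorem applies.
The limits do not depend on the subsequence.

(b) By \eqref{anu} and \eqref{bv},
$\nu-\nu'=c_0\delta_0+c_\infty\delta_\infty+\sum n_j\sigma_{-\rho_j}$, with
$c_0\in4\pi\mathbb Z$ and finitely many integers $n_j$. Thus
$\int K_\chi\,d(\nu-\nu')$ is the integral of $\chi$ against
$-c_0/2-2\pi\sum_{\rho_j<|\xi|}n_j$. This step function takes values in
$2\pi\mathbb Z$ and is bounded by $\pi/2$, so it vanishes. Equality of the
masses then gives $c_\infty=0$.
\end{proof}

For $q\in L^1$ we have $|a|\ge1$ on $(-\infty,0]$ by \eqref{unit}. Let
$\vartheta_q$ be the continuous argument of $a$ there with $\vartheta_q(0)=0$.

\begin{proposition}\label{prop:trace}
For $q\in\cD$ there is a unique $\nu=\nu[q]\in\cN$ with $Z\subset\C_+$ and
$\nu\{0,\infty\}=0$ such that $a=a_\nu$. On $\R_-$ we have
$d\mu=-\frac2{\pi\xi}\log|a|\,d\xi$, and
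\[ |\nu|=M(q),\qquad\int K_\chi\,d\nu=\int\chi\,\vartheta_q\,d\xi . \]
\end{proposition}

\begin{proof}
The function $a$ is continuous on $\overline{\C_+}\cup\{\infty\}$ and does not
vanish on $(-\infty,0]\cup\{\infty\}$. In its canonical factorization the zeros
can therefore accumulate only on a compact subset of $\R_+$, which also carries
the singular measure $m_s$. The Blaschke condition gives
$\sum\arg\zeta<\infty$. The measure
$d\mu=-\frac2{\pi\xi}(\log|a|\,d\xi-dm_s)$ is positive by \eqref{unit} and
finite by Lemma \ref{lem:bdry}. For the resulting $\nu$ we have $|a|=|a_\nu|$.
Both functions tend to $1$ at $i0$, so they coincide. Uniqueness follows from
\eqref{anu} and \eqref{bv}.

Some closed sector $\omega\le\arg z\le\pi$ meets no arc. Inside it $L_\nu$ is a
logarithm of $a$, so it extends continuously to the closed sector and to
$\infty$. Along interior rays it tends to $0$ at $0$ and to $-i|\nu|/2$ at
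$\infty$. Hence $\vartheta_q=\Im L_\nu$ on $\R_-$, and testing against $\chi$
gives the last formula.

We also obtain $\vartheta_q(-\infty)=-|\nu|/2$. By Lemma \ref{lem:bdry}, the
quantity $\vartheta_{\tau q}(-\infty)+M(\tau q)/2$ lies in $2\pi\mathbb Z$ and
is continuous in $\tau\in[0,1]$. It vanishes at $\tau=0$, so $|\nu|=M(q)$.
\end{proof}

\section{The Direct Scattering Map on $L^2$}\label{sec:map}

\subsection{Continuity and additivity}

\begin{theorem}\label{thm:map}
The map $q\mapsto\nu[q]$ extends continuously to $L^2$. The extension is
invariant under translations and conserved by \eqref{dnls}. It satisfies
\[ a_{\nu[q]}=a(\cdot\,;q),\qquad|\nu[q]|=M(q),\qquad\nu[q]\{0,\infty\}=0 . \]
If $q_n$ is bounded in $L^2$ and $q_n(\cdot+x_n)\to0$ in $\Lloc$, then
\begin{equation}\label{glue}
\nu[q_n]-\nu[q_n\one_{<x_n}]-\nu[q_n\one_{>x_n}]\to0 .
\end{equation}
\end{theorem}

The parts of $\nu[q]$ are, by definition, the $Z_q$ and $\mu_q$ of the
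introduction. The identity $|\nu[q]|=M(q)$ is \eqref{trace}.

\begin{proof}
\emph{Step 1: cutting regular potentials.} Let $q\in\cD$. By \eqref{wron} and
\eqref{unit}, the quotient $a/(u_-u_+)=1-zv_-v_+/(u_-u_+)$ has positive real
part on $(-\infty,0]$, and it equals $1$ at $0$. So Proposition
\ref{prop:trace} gives, for every $x$,
\begin{equation}\label{half}
\Big|\int K_\chi\,d\big(\nu[q]-\nu[q\one_{<x}]-\nu[q\one_{>x}]\big)\Big|
\le\frac\pi2\|\chi\|_1 .
\end{equation}
Let $q_n\in\cD$ be as in \eqref{glue}, and let $\nu,\nu_-,\nu_+$ be limits of
the three measures along a subsequence. Then $|\nu|=|\nu_-+\nu_+|$. Also
$a_\nu=a_{\nu_-+\nu_+}$, by \eqref{wron} and Lemma \ref{lem:int}. Lemma
\ref{lem:N}(b) gives $\nu=\nu_-+\nu_+$. This proves \eqref{glue} in $\cD$.

\emph{Step 2: the extension.} Let $q_n,q_n'\in\cD$ converge to $q$ in $L^2$,
with $\nu[q_n]\to\nu$ and $\nu[q_n']\to\nu'$. Then $|\nu|=|\nu'|=M(q)$ and
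$a_\nu=a_{\nu'}=a(\cdot\,;q)$. By Step 1 these limits do not change if both
sequences are cut off to $[-R_n,R_n]$, for any $R_n\to\infty$.

For fixed $R$, the two sequences cut off to $[-R,R]$ have the same limit in
$L^1$. So the difference of their phases $\vartheta$ tends to zero locally
uniformly. Letting $R_n\to\infty$ slowly gives $\int K_\chi\,d(\nu-\nu')=0$,
and therefore $\nu=\nu'$.

By weak compactness, $\nu[q_n]$ converges to a limit that depends only on $q$.
This defines a continuous extension. Translation invariance, conservation,
\eqref{glue} and \eqref{half} pass to $L^2$ by approximation.

\emph{Step 3: no mass at $0$ or $\infty$.} Let $\nu=\nu[q]$. Only finitely many
arcs leave $\{|\arg w|\le\pi/4\}$. Dominated convergence shows that
$a_\nu(i\rho)$ tends to $e^{-i\nu\{0\}/2}$ as $\rho\to0$ and to
$e^{-i\nu(\C)/2}$ as $\rho\to\infty$. By Lemma \ref{lem:bdry}, both $\nu\{0\}$
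and $\nu\{\infty\}$ lie in $4\pi\mathbb Z$.

Take $\chi\ge0$ and apply \eqref{half} to $\rho^{-1}\chi(\cdot/\rho)$, whose
kernel is $K_\chi(\cdot/\rho)$. Letting $\rho\to0$ and $\rho\to\infty$, we find
that the two atoms are additive under any cut up to an error of $\pi$. So they
are exactly additive. Cutting $q$ into finitely many pieces of mass less than
$4\pi$ shows that they vanish.
\end{proof}

\begin{lemma}\label{lem:split}
Let $q_n$ be bounded in $L^2$ and let $q_n(\cdot+x_n)\to\phi$ in $\Lloc$. If
$R_n\to\infty$ slowly enough, then along a subsequence
\[
\nu[q_n\one_{<x_n-R_n}]\to\nu_L,\qquad\nu[q_n\one_{>x_n+R_n}]\to\nu_R,\qquad
\nu[q_n]\to\nu_L+\nu[\phi]+\nu_R,
\]
\begin{equation}\label{Psilim}
\Psi(x_n+x,z;q_n)\to\Psi(x,z;\phi)\operatorname{diag}(a_{\nu_L},a_{\nu_R}),
\qquad z\in\C_+ .
\end{equation}
\end{lemma}

\begin{proof}
Choose $R_n$ so that $q_n(\cdot+x_n)\one_{[-2R_n,2R_n]}\to\phi$ in $L^2$, and
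apply \eqref{glue} at $x_n\pm R_n$. This gives the first line.

At $x_n-R_n$ the vector $(u_-,v_-)$ tends to $(a_{\nu_L},0)$. To the right of
this point it equals $u_-(x_n-R_n)$ times the Jost vector of
$q_n\one_{>x_n-R_n}$, up to an error that tends to zero by \eqref{gron}. Lemma
\ref{lem:int} now gives the first column of \eqref{Psilim}. The second column is
symmetric.
\end{proof}

\subsection{Eigenvalues}

\begin{lemma}\label{lem:eig}
Let $M(q)\le M$ and $\zeta\in Z_q$. There are a solution $\psi=(f,g)$ of
\eqref{KN} at $z=\zeta$ and a unit interval $I$ such that
\[ \|\psi\|_{L^2(\R)}\le1,\qquad\|\psi\|_{L^2(I)}\ge\kappa,\qquad\|q\|_{L^2(I)}\ge\kappa . \]
Here $\kappa=\kappa(\zeta,M)>0$ is uniform for $\zeta$ in compact subsets of
$\UU$.
\end{lemma}

\begin{proof}
First let $q\in\cD$. Then $\zeta\in\C_+$ and $a(\zeta)=0$, so there is an
exponentially decaying solution with $\|\psi\|_2=1$. Integrate the identity
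\[
(|f|^2-|\zeta||g|^2)_x=2\Im\zeta\,(|f|^2+|\zeta||g|^2)
+2\Re\big((\zeta+|\zeta|)qg\bar f\big).
\]
Since $\Im\zeta=\big|\zeta+|\zeta|\big|\sin(\frac12\arg\zeta)$, we get
$\int|q||\psi|^2\gtrsim1$, uniformly up to $\R_-$.

Let $m_j$ and $p_j$ be the $L^2$ norms of $q$ and $\psi$ on $(j,j+1)$. By
Gronwall's inequality $|\psi|\lesssim p_j$ there. H\"older's inequality gives
\[ 1\lesssim\sum_jm_jp_j^2\le M^{1/4}\sup_j(m_jp_j)^{1/2}, \]
which proves the claim.

For $q\in L^2$ take $q_n\to q$ with $q_n\in\cD$, and $\zeta_n\to\zeta$ with
$\zeta_n\in Z_{q_n}$. The intervals $I_n$ remain bounded because
$\|q_n\|_{L^2(I_n)}\ge\kappa$. A subsequence of the $\psi_n$ converges locally
uniformly to the required solution.
\end{proof}

\subsection{Reflectionless potentials}

\begin{proposition}\label{prop:refl}
Let $\phi$ be reflectionless with $Z_\phi=\{\zeta_1,\dots,\zeta_N\}$. Then
$\phi$ is an $N$-fold Darboux transform of zero. That is, \eqref{KN} with
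potential $\phi$ has a solution $e^{-izx}(F,G)$, where $F,G$ are polynomials in
$z$ with $F(x,0)=1$, $\deg G<\deg F=N$ and
\begin{equation}\label{FG}
FF^*+zGG^*=\prod_j(1-z/\zeta_j)(1-z/\bar\zeta_j).
\end{equation}
Moreover, $\nu[\phi]=\sigma_\zeta$ if and only if
$\phi=e^{i\gamma}Q_\zeta(\cdot-y)$ for some $\gamma,y\in\R$.
\end{proposition}

\begin{proof}
We recall the Darboux transformation \cite{PSS,BP}. Let $q$ be Schwartz, and let
$\zeta=\lambda_1^2$ be a zero of $a$ with $\lambda_1$ in the open first
quadrant. Let $\eta$ be the decaying solution of $\eta_x=U(\lambda_1)\eta$. Put
$\ell=\lambda_1|\eta_1|^2+\bar\lambda_1|\eta_2|^2$ and
\[
D=\begin{pmatrix}1+pz&s\lambda\\-\bar s\lambda&1+\bar pz\end{pmatrix},\qquad
p=-\frac{\bar\ell}{|\zeta|\ell},\qquad
s=\frac{(\zeta-\bar\zeta)\eta_1\bar\eta_2}{|\zeta|\ell}.
\]
Then $D(\lambda_1)\eta=0$ and $\det D=(1-z/\zeta)(1-z/\bar\zeta)$. Hence
$(D_x+DU)D^{-1}$ has no poles. Expanding it at $\lambda=0$ and $\lambda=\infty$
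identifies it with the matrix $\tilde U$ of the Schwartz potential
$\tilde q=q+s_x$. Since $p$ tends to $-1/\zeta$ at $-\infty$ and to
$-1/\bar\zeta$ at $+\infty$, we have $\tilde a=a\,(1-z/\bar\zeta)/(1-z/\zeta)$.
Thus $\nu[\tilde q]=\nu[q]-\sigma_\zeta$. The bounds $|p|=|\zeta|^{-1}$ and
$|s|\le2|\zeta|^{-1/2}$ are uniform up to $\R_-$.

Take Schwartz functions $\phi_n\to\phi$ in $L^2$, and remove successively the
$N$ zeros that converge to $Z_\phi$. The resulting potentials tend to zero in
$L^2$, by \eqref{trace}. The product $D_n$ of the $N$ matrices has bounded
coefficients and solves $\partial_xD_n=\tilde U_nD_n-D_nU_n$. A subsequence
converges locally uniformly to a solution of $D_x=-iz\sigma_3D-DU$. The first
column $(F,\lambda G)$ of the adjugate of $D$ has the stated properties.

Now let $N=1$, $\zeta=\rho e^{i\alpha}$ and $F=1+Az$. The pair $(F,G)$ solves the
first line of \eqref{jost}. This means
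\[ A_x=\phi G,\qquad G_x=-\bar\phi,\qquad\bar\phi A=2iG . \]
By \eqref{FG} we may write $A=-e^{-i\varphi}/\rho$ and
$|G|^2=2(\cos\varphi-\cos\alpha)/\rho$. Therefore
\[
\varphi_x=\tfrac12|\phi|^2=4\rho(\cos\varphi-\cos\alpha),\qquad
G_x=2i\rho e^{i\varphi}G,\qquad\phi=2i\rho e^{-i\varphi}\bar G .
\]
As $\phi\ne0$, the angle $\varphi$ increases from $-\alpha$ to $\alpha$. After a
translation, $\tan\frac\varphi2=\tan\frac\alpha2\tanh(2\rho x\sin\alpha)$, or
$\tan\frac\varphi2=4\rho x$ if $\alpha=\pi$. This gives $|\phi|=R_\zeta$ and
$(\arg\phi)_x=-2\Re\zeta-\frac34|\phi|^2$, which is \eqref{sol}.

Conversely, for $\alpha<\pi$ these formulas show that
$a(z;Q_\zeta)=(1-z/\zeta)/(1-z/\bar\zeta)$, so $\nu[Q_\zeta]=\sigma_\zeta$. The
case $\alpha=\pi$ follows because $\zeta\mapsto Q_\zeta$ is continuous from
$\UU$ to $L^2$.
\end{proof}

\section{Uniform Estimates near the Real Axis}\label{sec:unif}

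In Sections \ref{sec:unif}--\ref{sec:alg} we fix a solution $q$ of \eqref{dnls}.
Unless stated otherwise, $\nu,Z,\mu,a$ denote the data of $q_0$.

\subsection{The positive axis}
Define $T$ by \eqref{T} with $s=0$. Away from the zeros of $a$ it is the locally
uniform limit in $\C_+$ of the transfer matrices of Schwartz solutions. By the
maximum principle it is holomorphic in $\C_+$. With $\theta=\theta(z;x-y,t)$,
\begin{equation}\label{two}
aT_{11}=e^{-i\theta}X_1-e^{i\theta}Y_1,\qquad
aT_{22}=e^{i\theta}X_2-e^{-i\theta}Y_2,
\end{equation}
where
\begin{align*}
X_1&=u_-(x;q(t))\,u_+(y;q_0),&Y_1&=z\,v_+(x;q(t))\,v_-(y;q_0),\\
X_2&=u_+(x;q(t))\,u_-(y;q_0),&Y_2&=z\,v_-(x;q(t))\,v_+(y;q_0).
\end{align*}

\begin{lemma}\label{lem:pos}
Let $0<2r<\xi$ and $\Pi_r=\{z\in\C_+:|z-\xi|<r\}$. Suppose that, for one choice
of sign, $|e^{\pm2i\theta}|\le\Lambda$ on $\Pi_{2r}$. Then
\[ |e^{\pm i\theta}T_{jj}(z)|\le e^{C\Im z},\qquad z\in\Pi_r,\quad j=1,2, \]
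where $C$ depends only on $q_0,\xi,r,\Lambda$.
\end{lemma}

\begin{proof}
Fix $z_1\in\Pi_{2r}$ with $a(z_1)\ne0$. It suffices to prove a uniform estimate
for Schwartz solutions with data close to $q_0$; for these $|a(z_1)|$ is bounded
below. The function $H=e^{\pm i\theta}T_{jj}$ is then entire, and $|H|\le1$ on
the diameter of $\Pi_{2r}$. By \eqref{quad} and \eqref{two}, we have
$|a|\le C_1$ and $|aH|\le C_1$ on $\Pi_{2r}$.

Let $P$ be the Poisson integral in $\Pi_{2r}$ of the function equal to
$\log(C_1/|a|)\ge0$ on the semicircle and to $0$ on the diameter. Subharmonicity
of $\log|H|$ and of $\log|a|$ gives
\[ \log|H|\le P\le\log(C_1/|a|). \]
The explicit Poisson kernel of a half-disc shows that
$P(z)\lesssim P(z_1)\Im z$ on $\Pi_r$. The lemma follows.
\end{proof}

\subsection{The negative axis}
Fix $\omega\in(\pi/2,\pi)$ larger than the arguments of all nonreal points of
$Z$, and let $\Omega=\{\omega<\arg z<\pi\}$. We write $\mathcal H^2(\Omega)$ for
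the Hardy space of holomorphic functions that are Cauchy integrals of their
boundary values in $L^2(\partial\Omega)$. Its elements satisfy
\begin{equation}\label{pt}
|F(z)|\lesssim\|F\|_{\mathcal H^2}\operatorname{dist}(z,\partial\Omega)^{-1/2}.
\end{equation}
A bounded sequence that converges pointwise in $\Omega$ converges weakly on
$\partial\Omega$.

In the next two lemmas, $\phi\in L^2$ satisfies $Z_\phi\subset Z$ and
$M(\phi)\le M(q_0)$. Let $\phi_n\in\cD$ with $\nu[\phi_n]\to\nu[\phi]$, and put
$a_n=a(\cdot\,;\phi_n)$. Since $\nu[\phi]\{0,\infty\}=0$, the zeros
$\zeta_{1,n},\dots,\zeta_{N,n}$ of $a_n$ in $\overline\Omega$ converge to the
real points of $Z_\phi$. Set
\[ h_n(z)=(z-1)^{-N-1}\prod_{j\le N}(z-\zeta_{j,n}),\qquad h=\lim h_n . \]

\begin{lemma}\label{lem:hardy}
For large $n$ and all $x$, the functions
\[
h_n/a_n,\qquad h_nu_\pm(x,\cdot\,;\phi_n)/a_n,\qquad
h_n\sqrt{-z}\,v_\pm(x,\cdot\,;\phi_n)/a_n
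\]
are bounded in $\mathcal H^2(\Omega)$ by a constant depending only on $q_0$.
\end{lemma}

\begin{proof}
On the ray $\arg z=\omega$ we have $|a_n|\gtrsim1$. Indeed, the Blaschke factors
of the $\zeta_{j,n}$ tend to $1$ uniformly there, and the rest of $\nu[\phi_n]$
stays at a positive angle from the ray. So by Lemma \ref{lem:int} the listed
functions are $O((1+|z|)^{-1})$ on the ray, uniformly in $n$. For each $n$ they
are continuous on $\overline\Omega$ and $O(1/|z|)$ at infinity. It remains to
bound them in $L^2(\R_-)$.

Let $\Gamma=(u_-u_++zv_-v_+)/a_n$. On $\R_-$, \eqref{wron} and \eqref{unit} give
\[
\Re\Gamma=\frac{|u_-u_+|^2-|zv_-v_+|^2}{|a_n|^2}
=\frac{|u_-|^2+|u_+|^2-1}{|a_n|^2}
\ge\frac{|u_\pm|^2}{|a_n|^2}=\frac{1+|z||v_\pm|^2}{|a_n|^2}.
\]
The function $h_nh_n^*\Gamma$ is holomorphic in $\Omega$, continuous on
$\overline\Omega$, and $O(|z|^{-2})$. By Cauchy's theorem,
$\int_{\R_-}|h_n|^2\Re\Gamma$ is at most the integral of $|h_nh_n^*\Gamma|$ over
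the ray, which is bounded.
\end{proof}

\begin{lemma}\label{lem:approx}
There are $\phi_n\in C_c^\infty$ converging to $\phi$ in $L^2$ such that, almost
everywhere on $\R_-$, $b_n=b(\cdot\,;\phi_n)$ converges and $a_n$ converges to
the boundary value of $a(\cdot\,;\phi)$. The measure $\mu_\phi$ is absolutely
continuous on $\R_-$.
\end{lemma}

\begin{proof}
For compactly supported $w\in L^2$ and $\xi<0$, consider the scattering matrix
\[
S[w]=\begin{pmatrix}a&|\xi|^{1/2}\bar b\\|\xi|^{1/2}b&\bar a\end{pmatrix}(\xi;w)\in SU(1,1).
\]
It is multiplicative under concatenation of potentials. We claim that if
$\|w_n\|_2\to0$, then $\log\|S[w_n]\|\to0$ in $L^1_{\rm loc}(\R_-)$ and
$S[w_n]\to I$ locally in measure.

By continuity in $L^1$ we may take the $w_n$ smooth. The first assertion follows
from $\log\|S\|=\operatorname{arccosh}|a|$ and from the bound
$\int_{\R_-}|\xi|^{-1}\log|a(\xi;w)|\,d\xi\le\frac\pi2M(w)$. For the second,
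Lemma \ref{lem:hardy} with $\phi=0$ shows that $h/a(\cdot\,;w_n)\to h$ weakly in
$L^2(\R_-)$. Since $|a|\ge1$, the convergence is strong. This proves the claim.

It follows that, as $R\to\infty$, the matrices $S[\phi\one_{[-R,R]}]$ converge
locally in measure, and the logarithms of their norms converge in
$L^1_{\rm loc}$. Mollify and pass to a subsequence. We obtain $\phi_n$ for which
$a_n$ and $b_n$ converge a.e.\ and $\log|a_n|$ is locally uniformly integrable.
The weak convergence of $h_n/a_n$ identifies the limit of $a_n$. Uniform
integrability and Lemma \ref{lem:N}(a) give the last statement.
\end{proof}

Given $t_n\to\infty$, Theorem \ref{thm:gwp} lets us choose Schwartz solutions
$\tilde q_n$ whose data form a subsequence of those in Lemma \ref{lem:approx}
for $\phi=q_0$, and such that
\begin{equation}\label{diag}
\sup_{0\le t\le t_n}\|\tilde q_n(t)-q(t)\|_2\to0 .
\end{equation}

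\section{Long-Time Asymptotics along Rays}\label{sec:rays}

\subsection{Away from the stationary point}

\begin{proposition}\label{prop:ray}
Let $t_n\to\infty$ and $-x_n/(4t_n)\to\xi_0\in[-\infty,\infty]$. Suppose that
\[ \nu[q(t_n)\one_{<x_n}]\to\nu_L,\qquad\nu[q(t_n)\one_{>x_n}]\to\nu_R . \]
Then $\mu_L\ge\mu$ on $(\xi_0,\infty)$, and $Z_L$ contains the nonreal points of
$Z$ with $\Re\zeta>\xi_0$. Likewise $\mu_R\ge\mu$ on $(-\infty,\xi_0)$, and
$Z_R$ contains the nonreal points of $Z$ with $\Re\zeta<\xi_0$.
\end{proposition}

\begin{proof}
We treat $\nu_L$. For $\nu_R$ one argues in the same way with
$e^{-i\theta}T_{22}$ and the last identity in \eqref{scat}. Recall that
$\mu\{0\}=0$.

\emph{The zeros and the positive axis.} Fix $y$, let $\nu_y=\nu[q_0\one_{>y}]$,
and take $(x,t)=(x_n,t_n)$ in \eqref{two}. On compact subsets of
$\C_+\cap\{\Re z>\xi_0\}$ we have $e^{2i\theta}\to0$. Hence
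\[ a\,e^{i\theta}T_{11}=X_1-e^{2i\theta}Y_1\to a_{\nu_L+\nu_y} \]
there. So every zero of $a$ in this region is a zero of $a_{\nu_L+\nu_y}$, of at
least the same order.

If $\xi-2r>\max(\xi_0,0)$, then $|e^{2i\theta}|\le1$ on $\Pi_{2r}$ for large $n$.
Lemma \ref{lem:pos} gives $|a_{\nu_L+\nu_y}|\le e^{C\Im z}|a|$ on $\Pi_r$. By
\eqref{bv}, $\mu_L+\mu_y\ge\mu$ on $(\xi-r,\xi+r)$. Finally let $y\to\infty$, so
that $|\nu_y|\to0$.

\emph{The negative axis.} Let $I$ be an open interval compactly contained in
$(\xi_0,0)$. Evaluate the Jost functions of $\tilde q_n(t_n)$ at $x_n$, and put
\[ F_n=h_nu_-/a_n,\qquad G_n=h_nu_+/a_n,\qquad H_n=h_n\sqrt{-z}\,v_+/a_n . \]
These are bounded in $\mathcal H^2(\Omega)$. By \eqref{diag}, $F_n$ and $G_n$
converge weakly to $ha_{\nu_L}/a$ and $ha_{\nu_R}/a$. The first identity in
\eqref{scat} becomes
\begin{equation}\label{jump}
\frac{F_n}{\bar a_n}=\frac{h_n}{\bar h_n}\,\bar G_n-r_ne^{2i\theta_n}H_n,\qquad
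r_n=\frac{|\xi|^{1/2}b_n}{\bar a_n},\quad\theta_n=\theta(\cdot\,;x_n,t_n).
\end{equation}
The coefficients $1/\bar a_n$, $h_n/\bar h_n$ and $r_n$ are bounded by $1$. They
converge a.e.\ to $1/\bar a$, to $1$, and to some $r_\infty$.

We claim that $\int_I\chi r_ne^{2i\theta_n}H_n\to0$ for every
$\chi\in L^\infty(I)$. The functions $e^{2i\theta_n}H_n$ are bounded in $L^2(I)$
independently of $(x_n,t_n)$. So we may replace $\chi r_n$ by $\chi r_\infty$,
and then by a function $g\in C_c^\infty(I)$. Extend $g$ to a smooth function
supported in a thin rectangle over $I$. Stokes' theorem and \eqref{pt} give
\[
\Big|\int_Ige^{2i\theta_n}H_n\Big|\le2\iint_{\C_+}|\bar\partial g|\,|e^{2i\theta_n}H_n|
\lesssim\int_0^1e^{-ct_n\eta}\eta^{-1/2}d\eta\to0
\]
for some $c>0$, as claimed.

Taking weak limits in \eqref{jump}, we obtain
$|a_{\nu_L}|=|a||a_{\nu_R}|\ge|a|$ a.e.\ on $I$. Since $\mu$ is absolutely
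continuous there, \eqref{bv} gives $\mu_L\ge\mu$ on $I$.
\end{proof}

\subsection{At the stationary point}
We call $\phi$ the \emph{profile at $(x_n,t_n)$} if $t_n\to\infty$ and
$q(t_n,\cdot+x_n)\to\phi$ in $\Lloc$.

\begin{proposition}\label{prop:profile}
Let $\phi$ be the profile at $(x_n,t_n)$, and let
$-x_n/(4t_n)\to\xi_0\in[-\infty,\infty]$. Then $\phi$ is reflectionless and
$Z_\phi\subset Z$. The nonreal points of $Z_\phi$ are simple and have real part
$\xi_0$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:split} with $R_n=o(\log t_n)$. It gives
$\nu=\nu_L+\nu[\phi]+\nu_R$, so $Z_\phi\subset Z$. Proposition \ref{prop:ray} at
the points $x_n\mp R_n$ shows that $\mu_\phi$ is carried by $\{\xi_0\}$, and that
the nonreal points of $Z_\phi$ have real part $\xi_0$. Since $\mu$ has no atoms
outside $\R_+$, we also obtain
\begin{equation}\label{neg}
\mu_L=\one_{>\xi_0}\,\mu\quad\text{and}\quad\mu_R=\one_{<\xi_0}\,\mu
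\qquad\text{on }\R_- .
\end{equation}
It remains to exclude multiple zeros and an atom at $\xi_0>0$. We may assume
that $\xi_0$ is finite.

Fix $y$. Form $X_1,Y_1$ and the phase $\theta_1$ from the points
$(x_n-R_n,t_n)$ and $(y,0)$. Form $X_2,Y_2$ and $\theta_2$ from
$(x_n+R_n,t_n)$ and $(-y,0)$. Put
$\tilde Y_2=e^{2i(\theta_1-\theta_2)}Y_2=e^{-4i(R_n+y)z}Y_2$. By \eqref{two},
\[ X_1=e^{2i\theta_1}Y_1+aE_1,\qquad e^{2i\theta_1}X_2=\tilde Y_2+aE_2, \]
where $E_1,E_2$ are holomorphic in $\C_+$. By Lemma \ref{lem:pos}, for each fixed
$n$ they are bounded near every point of $\R_+$. Differentiate the first
identity in $z$, multiply by $X_2$, and use both identities to eliminate
$e^{2i\theta_1}$. The result is
\begin{equation}\label{W}
\begin{aligned}
W_n:={}&2i(\partial\theta_1)X_1X_2-(\partial X_1)X_2+(\partial Y_1)\tilde Y_2\\
={}&2i(\partial\theta_1)aE_1X_2-\partial(aE_1)X_2-aE_2\,\partial Y_1 .
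\end{aligned}
\end{equation}
The first line shows that, locally uniformly in $\C_+$,
\[
W_n/t_n\to8i(z-\xi_0)a_{\nu'},\qquad
\nu'=\nu_L+\nu_R+\nu[q_0\one_{>y}]+\nu[q_0\one_{<-y}].
\]
By the second line, $W_n$ vanishes to order at least $m-1$ at a zero of $a$ of
order $m$. Hence so does $a_{\nu'}$. Letting $y\to\infty$, we see that this zero
occurs at most once in $Z_\phi$.

Now let $\xi_0>0$, and put
\[ \mathcal I(z)=\exp\Big(-\frac{i\,\xi_0\,\mu\{\xi_0\}}{2(z-\xi_0)}\Big). \]
By \eqref{anu}, $|a|\lesssim|\mathcal I|$ in the first quadrant. Let
$B\subset\C_+$ be a small disc tangent to $\R$ at $\xi_0$. For
$z\in\overline B\setminus\{\xi_0\}$ we have $\Im z\ge4|z-\xi_0|^2$, and
$|\mathcal I|$ varies by a bounded factor on the disc of radius $|z-\xi_0|^2$
about $z$. Cauchy's estimate and \eqref{quad}, applied to the two lines of
\eqref{W}, give
\[
|z-\xi_0|^2|W_n|\le Ct_n,\qquad|z-\xi_0|^2|W_n|\le C_n|\mathcal I|
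\qquad\text{on }\overline B\setminus\{\xi_0\},
\]
where $C$ is independent of $n$.

Thus $(z-\xi_0)^2W_n/\mathcal I$ is bounded in $B$. Since $|\mathcal I|$ is
constant on $\partial B\setminus\{\xi_0\}$, the maximum principle bounds this
quotient by $C't_n$. In the limit,
$|z-\xi_0|^3|a_{\nu'}|\lesssim|\mathcal I|$ on $B$. By \eqref{atom},
$\mu'\{\xi_0\}\ge\mu\{\xi_0\}$. Letting $y\to\infty$ gives
$\mu_\phi\{\xi_0\}=0$.
\end{proof}

\section{Algebraic Solitons}\label{sec:alg}

Section \ref{sec:rays} does not locate the real points of $Z$, because $a$ does
not see them. We do this by following a soliton backwards in time.

Let $\cP$ be the set of all profiles of $q$. It is compact in $\Lloc$, invariant
under translations, and contains $0$. Fix a real point $\zeta\in Z$, and put
\[ c=-4\zeta,\qquad\cP_\zeta=\{\phi\in\cP:\zeta\in Z_\phi\}. \]
Since $\zeta$ is isolated in $Z$, Lemmas \ref{lem:split} and \ref{lem:N}(a) show
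that $\cP_\zeta$ is open in $\cP$.

Let $\Delta$ be a disc centered at $\zeta$. We take it so small that the closure
of the concentric disc $3\Delta$ lies in $\{|\arg(-z)|<\pi-\omega\}$ and
contains no other point of $Z$. From \eqref{anu} we get the following fact.
\begin{equation}\label{unitfac}
\parbox{0.85\textwidth}{If $Z'\subset Z$, $|\nu'|\le|\nu|$ and $\mu'(\R_-)=0$,
then $a_{\nu'}$ and $1/a_{\nu'}$ extend holomorphically to $3\Delta$, with
bounds independent of $\nu'$.}
\end{equation}

\begin{lemma}\label{lem:cont}
For $\phi\in\cP$ the matrix $\Psi(x,\cdot\,;\phi)$ extends meromorphically to
$3\Delta$, with at most a pole at $\zeta$. It is bounded on $\partial\Delta$
uniformly in $x$ and $\phi$. If there is a pole, all four entries have poles of
the same order. Moreover, there is a compact set $\mathcal K\subset\cP$ such that
the following are equivalent for $\phi\in\cP$:
\begin{itemize}
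\item[(a)] $\phi\in\cP_\zeta$;
\item[(b)] some translate of $\phi$ belongs to $\mathcal K$;
\item[(c)] $\Psi(x,\cdot\,;\phi)$ has a pole at $\zeta$ for one, and hence for
every, $x$.
\end{itemize}
\end{lemma}

\begin{proof}
In this proof $a=a(\cdot\,;\phi)$. Take $\phi_n$ from Lemma \ref{lem:approx}.
Since $\mu_\phi=0$, we have $|a_n|\to1$ and $b_n\to0$ a.e.\ on $\R_-$. Write the
identities \eqref{scat} in the form \eqref{jump} and pass to weak limits. This
gives
\[ u_\mp=a\bar u_\pm,\qquad v_\mp=-a\bar v_\pm\qquad\text{a.e.\ on }\R_- . \]
Thus $hu_-$ in the upper half of $3\Delta$ and $hau_+^*$ in the lower half are
locally of Hardy class and have the same boundary values. By Morera's theorem
they form one holomorphic function. The same holds for the other entries.

By Lemma \ref{lem:hardy} and \eqref{pt}, $\|h\Psi\|\lesssim|\Im z|^{-1/2}$. The
mean value inequality then bounds $h\Psi$ uniformly on $\overline\Delta$. On the
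real axis, $|u_-|=|u_+|$ and $|v_-|=|v_+|$, while \eqref{wron} gives
$|u_+|^2-|z||v_+|^2=1$. So the orders of the poles agree. They do not depend on
$x$, because the transfer matrix of \eqref{KN} is entire and invertible.

Let $\kappa$ be as in Lemma \ref{lem:eig}. Let $\mathcal K$ consist of those
$\phi\in\cP$ for which \eqref{KN} at $z=\zeta$ has a solution with
$\|\psi\|_2\le1$ and $\|\psi\|_{L^2(0,1)}\ge\kappa$. This set is closed, and (a)
implies (b) by Lemma \ref{lem:eig}.

If (c) fails, the maximum principle shows that
$\Psi(x,\zeta)e^{-i\zeta x\sigma_3}$ is a bounded fundamental matrix with
constant nonzero determinant. No nonzero solution is then in $L^2$, so (b)
fails. Finally, if (a) fails then $h(\zeta)\ne0$, so (c) fails.
\end{proof}

\begin{lemma}\label{lem:step}
Let $\eps>0$, and suppose that the profile at $(x_n,t_n)$ lies in $\cP_\zeta$.
There are an integer $m\ge1$ and a number $y$ with $|y+cm|\le\eps m$ such that,
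along a subsequence, the profile at $(x_n+y,t_n-m)$ lies in $\mathcal K$.
\end{lemma}

\begin{proof}
Pass to a diagonal subsequence along which $x_n/t_n$ converges in
$[-\infty,\infty]$, and along which, for every $m\ge0$, there are a profile
$\phi_m$ at $(x_n,t_n-m)$ and measures $\nu_L^m,\nu_R^m$ as in Lemma
\ref{lem:split}. By \eqref{neg} and \eqref{unitfac}, the matrices
\[ \Lambda_m=\operatorname{diag}\big(a_{\nu_L^m}/a_{\nu_L^0},\ a_{\nu_R^m}/a_{\nu_R^0}\big) \]
and their inverses extend to $3\Delta$, with bounds independent of $m$.

\emph{Step 1: the pole persists.} Fix $m$ and $y$. Let $T_n$ be the transfer
matrix of $\tilde q_n$ from $(x_n,t_n)$ to $(x_n+y,t_n-m)$. On the upper half of
$3\Delta$, \eqref{T} and Lemma \ref{lem:hardy} give
\[ \|T_n\|\le C_{m,y}\,|a_n|\,|h_n|^{-2}(\Im z)^{-1}. \]
By \eqref{anu}, the area integral of $\log^+|a_n|$ there is bounded. Using the
symmetry of $T_n$ under $z\mapsto\bar z$, we see that the subharmonic functions
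$\log^+\|T_n\|$ are bounded in $L^1(3\Delta)$. Hence the $T_n$ form a normal
family.

By \eqref{T} and \eqref{Psilim}, any limit $T_\infty$ satisfies
\begin{equation}\label{link}
\Psi(y,z;\phi_m)\,\Lambda_m\,e^{-i\theta(z;y,-m)\sigma_3}=T_\infty\,\Psi(0,z;\phi_0)
\quad\text{in }3\Delta .
\end{equation}
Here $T_\infty$ is holomorphic with determinant one. So $\Psi(y,\cdot\,;\phi_m)$
has a pole of the same order $k\ge1$ as $\Psi(0,\cdot\,;\phi_0)$. By Lemma
\ref{lem:cont} there is $y_m$ with $\phi_m(\cdot+y_m)\in\mathcal K$.

\emph{Step 2: its position.} Suppose that $N_m:=|y_m+cm|>\eps m$ for all
$m\ge1$, and put $\theta_m=\theta(\cdot\,;y_m,-m)$. The holomorphic matrix
$A=(z-\zeta)^k\Psi(0,z;\phi_0)$ has determinant $O((z-\zeta)^{2k})$, and none of
its entries vanishes at $\zeta$. So $w=(A_{22},-A_{21})^{\rm t}$ satisfies
$Aw=O((z-\zeta)^{2k})$.

Let $(f_m,g_m)$ be the first row of $(z-\zeta)^k\Psi(y_m,z;\phi_m)\Lambda_m$.
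These functions are holomorphic and uniformly bounded in $\Delta$. Apply
\eqref{link} to $w$ and set $\beta=A_{21}/A_{22}$. We get
\[ f_m=e^{2i\theta_m}\beta g_m+O((z-\zeta)^{2k}). \]
Differentiating and eliminating the exponential gives
\[
g_m\partial f_m-f_m\partial g_m
=\big(2i\partial\theta_m+\beta^{-1}\partial\beta\big)f_mg_m+O((z-\zeta)^{2k-1}).
\]
This is an identity between Taylor coefficients at $\zeta$. We have
$\partial\theta_m=y_m+cm-4m(z-\zeta)$. So, along a subsequence,
$\partial\theta_m/N_m$ converges to a polynomial that does not vanish at $\zeta$.
Divide by $N_m$ and let $m\to\infty$. Along a further subsequence, $f_mg_m$
converges to a function that vanishes at $\zeta$ to order at least $2k-1$.

Consequently the limit of $(u_-v_+/a)(y_m,\cdot\,;\phi_m)$ has at most a simple
pole at $\zeta$. We may assume that $\phi_m(\cdot+y_m)\to\phi_\infty\in\mathcal K$
in $\Lloc$. By Lemma \ref{lem:split}, that limit equals
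$(u_-v_+/a)(0,\cdot\,;\phi_\infty)$, because the factors $a_{\nu_L}a_{\nu_R}$
cancel. But both $u_-$ and $v_+$ have poles for $\phi_\infty$, by Lemma
\ref{lem:cont}. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:alg}
If the profile at $(x_n,t_n)$ lies in $\cP_\zeta$, then $x_n/t_n\to-4\zeta$.
\end{proposition}

\begin{proof}
Let $2\eta>0$ be the distance between the disjoint compact sets $\mathcal K$ and
$\cP\setminus\cP_\zeta$. Call $(x,t)$ \emph{marked} if
$d(q(t,\cdot+x),\mathcal K)<\eta$. Every profile along marked points lies in
$\cP_\zeta$.

Fix $\eps>0$. There is $t_0$ such that, for every marked $(x,t)$ with
$t\ge t_0$, some marked $(x',t')$ satisfies
\[ 1\le t-t'\le t/2,\qquad|x-x'-c(t-t')|\le\eps(t-t'). \]
Indeed, a sequence of counterexamples with $t\to\infty$ would contradict Lemma
\ref{lem:step}.

Iterating, we reach a marked point with $0\le t'<t_0$. Such points have bounded
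$x'$, because $q([0,t_0])$ is compact in $L^2$ and $d(0,\mathcal K)\ge2\eta$.
Hence $|x-ct|\le\eps t+C_\eps$ for every marked point with $t\geq0$. By Lemma
\ref{lem:cont}, $(x_n+y,t_n)$ is marked for some fixed $y$ and all large $n$.
\end{proof}

\section{Soliton Resolution and Stability}\label{sec:final}

\subsection{Soliton resolution}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) We extract profiles inductively. Given $\phi_1,\dots,\phi_J$, let
\[
w_n^J=q(t_n)-\sum_{k\le J}\phi_k(\cdot-x_{k,n}),\qquad
\eps_J=\limsup_n\|w_n^J\|_* .
\]
Stop if $\eps_J=0$. Otherwise choose a subsequence and points $x_{J+1,n}$ such
that $w_n^J$ has norm at least $\eps_J/2$ on $(x_{J+1,n},x_{J+1,n}+1)$. These
points diverge from the earlier ones, near which $w_n^J$ tends to zero locally.
Along a further subsequence they carry a profile $\phi_{J+1}$ with
$\|\phi_{J+1}\|_2\ge\eps_J/2$. The masses of the profiles add up to at most
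$M(q_0)$, so $\eps_J\to0$. We pass to a diagonal subsequence.

By Proposition \ref{prop:profile}, each $\phi_k$ is reflectionless and its
nonreal eigenvalues are simple. The set $Z_{\phi_k}$ is nonempty by
\eqref{trace}. By Propositions \ref{prop:profile} and \ref{prop:alg},
$x_{k,n}/t_n\to-4\Re\zeta$ for every $\zeta\in Z_{\phi_k}$. So $\phi_k$ is a
bound state and travels with the stated velocity.

Now cut $q(t_n)$ at the points $x_{k,n}\pm R_n$, $k\le J$, with $R_n\to\infty$
slowly. By Theorem \ref{thm:map},
\[ \nu[q_0]=\sum_{k\le J}\nu[\phi_k]+\nu^J, \]
where $\nu^J$ is the limit of the sum of the measures of the $J+1$ remaining
pieces. These pieces have $\|\cdot\|_*\le\eps_J+o(1)$. By Lemmas \ref{lem:eig}
and \ref{lem:N}(a), a given $\zeta\in Z$ does not belong to $Z^J$ once $J$ is
large. Hence $Z=\bigsqcup_kZ_{\phi_k}$.

(ii) Let $\zeta\in Z$ be the only point of $Z$ on its vertical line, of
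multiplicity $m$, with $m=1$ if $\zeta$ is real. By (i) and Proposition
\ref{prop:refl}, every sequence of times has a subsequence with $m$ mutually
divergent profiles equal to $Q_\zeta$ up to phase. So the infimum over
$y_i,\gamma_i$ of
\[
\sum_{i\le m}d\big(e^{-i\gamma_i}q(t,\cdot+y_i),Q_\zeta\big)+\sum_{i\ne l}|y_i-y_l|^{-1}
\]
tends to zero as $t\to\infty$. Near-minimizers define $x_j(t)$ and $\gamma_j(t)$
such that
\begin{equation}\label{loc}
e^{-i\gamma_j(t)}q(t,\cdot+x_j(t))\to Q_{\zeta_j}\ \text{ in }\Lloc,\qquad
x_j(t)/t\to-4\Re\zeta_j .
\end{equation}
The second limit comes from Propositions \ref{prop:profile} and \ref{prop:alg}.
Under the hypothesis of (ii) this applies to every $\zeta_j$, and the $x_j(t)$
diverge from one another.

Let $\eps$ be the upper limit of the norm $\|\cdot\|_*$ of the remainder after
$J$ solitons. If $\eps>0$, then along some sequence of times there is a further
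profile $\phi$, divergent from the first $J$, with $\|\phi\|_2\ge\eps$. It is
reflectionless. Cutting as in (i) gives $Z_\phi\subset\{\zeta_j:j>J\}$. So
$\eps^2\le4\sum_{j>J}\arg\zeta_j$ by \eqref{trace}.

(iii) Take any sequence of times and a subsequence as in (i). Every profile at
$(-4\xi_0t_n,t_n)$ is zero, by Propositions \ref{prop:profile} and
\ref{prop:alg}. So we may also cut at $-4\xi_0t_n$, and we obtain
$\nu[q_0]=\nu_L+\nu_R$ along a subsequence. Proposition \ref{prop:ray} gives
$\mu_L=\one_{>\xi_0}\mu$. The cutting argument in (i), applied to the left half,
shows that $Z_L$ is the union of the $Z_{\phi_k}$ with $c_k<-4\xi_0$. The mass
of the left half tends to $|\nu_L|$, which is the stated value.
\end{proof}

\subsection{Stability}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Let $q_n$ be solutions with $q_n(0)\to Q_\zeta$ in $X$, let $t_n\in\R$ be
arbitrary, and put $w_n=q_n(t_n)$. It suffices to show that a subsequence of
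$w_n$ converges to $Q_\zeta$ in $X$, up to phases and translations.

By Theorem \ref{thm:map}, $\nu[w_n]\to\sigma_\zeta$. By Lemma \ref{lem:eig} and
equicontinuity, suitable translates of $w_n$ converge in $\Lloc$, along a
subsequence, to some $\phi\ne0$. Lemma \ref{lem:split} gives
$\sigma_\zeta=\nu_L+\nu[\phi]+\nu_R$ in $\cN$. This forces
$\nu[\phi]=\sigma_\zeta$. By Proposition \ref{prop:refl} we may translate and
rotate $w_n$ so that $\phi=Q_\zeta$. The masses converge, so $w_n\to Q_\zeta$ in
$L^2$.

If $X=H^1$, then also $E(w_n)\to E(Q_\zeta)$. Apply the inequality
$\|f\|_6^3\lesssim\|f\|_2^2\|f_x\|_2$ to $f=w_n-Q_\zeta$. It gives
$\|w_n\|_6^3\le C+o(1)\|\partial_xw_n\|_2$, so the energy bounds $w_n$ in $H^1$.
Hence $w_n\to Q_\zeta$ strongly in $L^6$ and weakly in $H^1$. Convergence of the
energies now gives $\|\partial_xw_n\|_2\to\|\partial_xQ_\zeta\|_2$, and the
convergence in $H^1$ is strong.

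Finally let $\Re\zeta<0$. For small $\delta$, Theorem \ref{thm:map} and
\eqref{trace} show that $Z_{q_0}$ consists of one point $\zeta'$ near $\zeta$ and
of points whose arguments add up to less than $\pi/2$. The latter have positive
real parts. So $\zeta'$ is simple and alone on its vertical line, and
\eqref{loc} applies to it.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BLP} H. Bahouri, T. M. Leslie, G. Perelman, \emph{$H^s$ bounds for the
derivative nonlinear Schr\"odinger equation}, Math. Res. Lett. 30 (2023).
\bibitem{BP} H. Bahouri, G. Perelman, \emph{Global well-posedness for the
derivative nonlinear Schr\"odinger equation}, Invent. Math. 229 (2022).
\bibitem{BJM} M. Borghese, R. Jenkins, K. McLaughlin, \emph{Long time asymptotic
behavior of the focusing nonlinear Schr\"odinger equation}, Ann. Inst. H.
Poincar\'e C 35 (2018).
\bibitem{CLL} G. Chen, J. Liu, B. Lu, \emph{Long-time asymptotics and stability
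for the sine-Gordon equation}, arXiv preprint (2020).
\bibitem{XC} X. Chen, \emph{Failure of fixed-profile modified scattering and
generalized modified scattering for the 1D defocusing cubic NLS},
arXiv:2608.02534.
\bibitem{CO} M. Colin, M. Ohta, \emph{Stability of solitary waves for derivative
nonlinear Schr\"odinger equation}, Ann. Inst. H. Poincar\'e C 23 (2006).
\bibitem{DM} M. Dieng, K. McLaughlin, \emph{Long-time asymptotics for the NLS
equation via $\bar\partial$ methods}, arXiv:0805.2807.
\bibitem{GGM} L. Gassot, P. G\'erard, P. D. Miller, \emph{A proof of the soliton
resolution conjecture for the Benjamin--Ono equation}, arXiv:2601.10488.
\bibitem{GW} B. Guo, Y. Wu, \emph{Orbital stability of solitary waves for the
nonlinear derivative Schr\"odinger equation}, J. Differential Equations 123
(1995).
\bibitem{HKNV} B. Harrop-Griffiths, R. Killip, M. Ntekume, M. Vi\c san,
\emph{Global well-posedness for the derivative nonlinear Schr\"odinger equation
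in $L^2(\R)$}, J. Eur. Math. Soc.; arXiv:2204.12548.
\bibitem{HKV} B. Harrop-Griffiths, R. Killip, M. Vi\c san, \emph{Large-data
equicontinuity for the derivative NLS}, Int. Math. Res. Not. (2023).
\bibitem{HN} N. Hayashi, P. I. Naumkin, \emph{Asymptotic behavior in time of
solutions to the derivative nonlinear Schr\"odinger equation revisited},
Discrete Contin. Dyn. Syst. 3 (1997).
\bibitem{HO} N. Hayashi, T. Ozawa, \emph{On the derivative nonlinear
Schr\"odinger equation}, Phys. D 55 (1992).
\bibitem{JLPS1} R. Jenkins, J. Liu, P. Perry, C. Sulem, \emph{Soliton resolution
for the derivative nonlinear Schr\"odinger equation}, Comm. Math. Phys. 363
(2018).
\bibitem{JLPS2} R. Jenkins, J. Liu, P. Perry, C. Sulem, \emph{Global existence
for the derivative nonlinear Schr\"odinger equation with arbitrary spectral
singularities}, Anal. PDE 13 (2020).
\bibitem{KN} D. J. Kaup, A. C. Newell, \emph{An exact solution for a derivative
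nonlinear Schr\"odinger equation}, J. Math. Phys. 19 (1978).
\bibitem{KV} A. V. Kitaev, A. H. Vartanian, \emph{Leading-order temporal
asymptotics of the modified nonlinear Schr\"odinger equation: solitonless
sector}, Inverse Problems 13 (1997).
\bibitem{KW} S. Kwon, Y. Wu, \emph{Orbital stability of solitary waves for
derivative nonlinear Schr\"odinger equation}, J. Anal. Math. 135 (2018).
\bibitem{La} H. Langer, \emph{Spectral functions of definitizable operators in
Krein spaces}, Lecture Notes in Math. 948, Springer, 1982.
\bibitem{LPS} J. Liu, P. Perry, C. Sulem, \emph{Long-time behavior of solutions
to the derivative nonlinear Schr\"odinger equation for soliton-free initial
data}, Ann. Inst. H. Poincar\'e C 35 (2018).
\bibitem{Mj} E. Mj{\o}lhus, \emph{On the modulational instability of
hydromagnetic waves parallel to the magnetic field}, J. Plasma Phys. 16 (1976).
\bibitem{PSS} D. Pelinovsky, A. Saalmann, Y. Shimabukuro, \emph{The derivative
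NLS equation: global existence with solitons}, Dyn. Partial Differ. Equ. 14
(2017).
\bibitem{Re} C. Remling, \emph{The absolutely continuous spectrum of Jacobi
matrices}, Ann. of Math. 174 (2011).
\bibitem{RR} M. Rosenblum, J. Rovnyak, \emph{Topics in Hardy classes and
univalent functions}, Birkh\"auser, 1994.
\bibitem{TT} T. Tao, C. Thiele, \emph{Nonlinear Fourier analysis},
arXiv:1201.5129.
\bibitem{YFL} Y. Yang, E. Fan, Y. Liu, \emph{Orbital stability of a soliton
solution for the derivative nonlinear Schr\"odinger equation in the $L^2$
space}, arXiv preprint.
\end{thebibliography}

\end{document}
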